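# Global smooth solutions for three-dimensional shear-thickening fluids with 11/5 ≤ p ≤ 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional incompressible power-law equations, with stress $(1+|Du|^2)^{(p-2)/2}Du$, have a global smooth solution for arbitrary smooth data when $11/5\le p\le 5/2$. The domain is the torus or the whole space. We also prove everywhere Hölder continuity of the gradient for the stationary three-dimensional $p$-Stokes system when $2\le p\le 5/2$, including the degenerate case.

## 1. Introduction

Let $\Omega$ be $\mathbb T^3$ or $\mathbb R^3$, and write $Du=\frac12(\nabla u+\nabla u^T)$. We study Ladyzhenskaya's equations

$$
\partial_tu+u\cdot\nabla u+\nabla\pi=\operatorname{div}S(Du)+f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0, \tag{1}
$$

where $S(E)=\nu(|E|)E$. The model viscosity is $\nu(y)=(1+y^2)^{(p-2)/2}$.

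### Previous results

The theory goes back to Ladyzhenskaya [11].

- For $p\ge 11/5$ there is a unique global strong solution, with $u\in L^\infty_tH^1_x\cap L^2_tH^2_x$ on finite time intervals [13, 16]. See [4] for uniqueness and time regularity in bounded domains. These results do not bound $\nabla u$ pointwise.
- In three dimensions, classical solutions are known for small data [1] or short times [3]. For large data there is partial regularity [17].
- In two dimensions, $\nabla u$ stays Hölder continuous for all time under various hypotheses on $\nu$ [9, 12].

Whether $\nabla u$ can blow up in three dimensions has remained open; see [14, §4.1] for a recent statement. Even for the homogeneous stationary system, Hölder continuity in dimension $n\ge3$ is posed as an open question by Diening, Kaplický and Schwarzacher [7, §3.3].

### New results

We use two hypotheses.

**(H1)** The map $E\mapsto\nu(|E|)$ is smooth, $\nu(0)>0$, and $0\le y\nu'(y)\le\frac12\nu(y)$.

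**(H2)** $\nu(y)\ge c_0(1+y)^{1/5}$ for some $c_0>0$.

Both hold for $\nu(y)=\nu_0+\nu_1(\mu+y^2)^{(p-2)/2}$ if $\nu_0\ge0$, $\nu_1,\mu>0$ and $11/5\le p\le5/2$. Put $H^\infty=\bigcap_kH^k(\Omega)$.

**Theorem 1.** *Assume (H1) and (H2). For every divergence-free $u_0\in H^\infty$ and every $f\in C^\infty([0,\infty);H^\infty)$, problem (1) has a unique solution $u\in C^\infty([0,\infty);H^\infty)$.*

**Theorem 2.** *Let $2\le p\le5/2$ and $\mu\ge0$. Let $u\in W^{1,p}_{\rm loc}$ be a weak solution, in an open subset of $\mathbb R^3$, of*

$$\operatorname{div}\big((\mu+|Du|^2)^{\frac{p-2}2}Du\big)=\nabla\pi,\qquad\operatorname{div}u=0 .$$

*Then $(\mu+|Du|^2)^{\frac{p-2}4}Du\in C^{\theta_0}_{\rm loc}$ and $\nabla u\in C_{\rm loc}^{2\theta_0/p}$, where $\theta_0>0$ is an absolute constant.*

We do not treat boundaries or exponents $p>5/2$. In particular, the Smagorinsky case $p=3$ remains open.

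### Method

We start from an idea of Crispo and Maremonti [6]. They estimate viscosity-weighted second derivatives by integrating by parts across the weight, so that each derivative of the viscosity costs a pointwise factor $|p-2|$. They keep the pressure as a perturbation instead of projecting it away. Their result concerns a stationary system with the full gradient and $p<2$ close to $2$. As they explain, it does not extend to $Du$, because $|\nabla u|/|Du|$ is unbounded.

We integrate by parts on spheres instead. This gives identities containing only derivatives of stress and strain, so that ratio never appears. The outcome is an estimate with the weight $|x|^{-1-2\theta}$. Such weights were used by Cordes [5] and Koshelev [10] under global bounds on the ellipticity ratio, which are unavailable here.

For the evolution we treat $\partial_tu$ as a force, following Nečas and Šverák [15]. In three dimensions this requires $\partial_tu\in L^\infty_tL^q_x$ with $q>3$. We obtain that bound from a monotonicity formula in time. Fractional differentiability of $\partial_tu$ in time-integrated norms was proved by Frehse and Schwarzacher [8].

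## 2. The constitutive law

Let $\mathbb M$ be the space of symmetric trace-free $3\times3$ matrices. For $M\in\mathbb M$ and a unit vector $n$, let $(Mn)_\tau$ be the part of $Mn$ orthogonal to $n$. Then

$$
\tfrac32(n\cdot Mn)^2+2|(Mn)_\tau|^2\le|M|^2,\qquad\text{so}\qquad |Mn|\le\sqrt{2/3}\,|M|. \tag{2}
$$

Assume (H1) and put

$$a=\sqrt{\nu(|E|)},\qquad V=aE,\qquad v=|V|,\qquad N=V/v .$$

Thus $S=aV$ and $E=V/a$. We regard $a$ as a function of $v$. Then (H1) says that

$$
0\le\iota:=\frac{d\log a}{d\log v}\le\frac15 . \tag{3}
$$

For any first derivative $\partial$ of a field $E$,

$$
\partial S=a(\partial V+\xi N),\qquad \partial E=a^{-1}(\partial V-\xi N),\qquad \xi=\iota\,N:\partial V, \tag{4}
$$

with $\xi N=0$ where $V=0$. Consequently

$$
\nu|\partial E|^2\le\partial S:\partial E,\qquad \tfrac{24}{25}|\partial V|^2\le\partial S:\partial E\le|\partial V|^2 . \tag{5}
$$

Let $F(E)=\int_0^{|E|}\nu(y)y\,dy$, so that $S=\nabla F$.

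**Lemma 3.** *For all $E,E_0\in\mathbb M$,*

$$B(E,E_0):=F(E)-F(E_0)-S(E_0):(E-E_0)\le\tfrac7{11}|V(E)-V(E_0)|^2 .$$

*Proof.* Since $\nu$ is nondecreasing, $F(E)\le v^2/2$. This settles the case $E_0=0$. Otherwise rescale so that $|E_0|=1$ and $\nu(1)=1$. For fixed $y=|E|$, both sides are affine in $E:E_0$. It therefore suffices to treat $E=\pm yE_0$.

Let $E=yE_0$. We have $dF=(1-\iota)v\,dv$ and $y=v/a\ge v(1-\log a)$. Hence

$$B\le\tfrac12(v-1)^2+\int_1^v\iota(t)\Big(\frac vt-t\Big)dt\le\Big(\frac12+\frac1{10}\Big)(v-1)^2 .$$

Let $E=-yE_0$. By (H1), $F(E_0)\ge2/5$. By (3) and the weighted AM–GM inequality,

$$y\le\max(v,v^{4/5})\le\tfrac{14}{11}v+\tfrac15\big(\tfrac{22}{35}\big)^4\le\tfrac{14}{11}v+\tfrac2{55}.$$

Thus $B\le\frac12v^2+\frac35+y\le\frac7{11}(1+v)^2$. ∎

## 3. Calculus on spheres

Write $x=rn$ with $n\in\mathbb S^2$, and put $s=\log r$. In Sections 3 and 4, $\langle\cdot\rangle$ is the average over $n$ at fixed $r$. The norms $\|\cdot\|_q$ and $\|\cdot\|=\|\cdot\|_2$ refer to this probability measure. The operators $\nabla_\tau,\operatorname{div}_\tau,\operatorname{curl}_\tau,\Delta_\tau$ are those of the unit sphere.

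Components are taken in an orthonormal frame whose third vector is $n$. Greek indices range over $\{1,2\}$, and repeated indices are summed.

Let $Y=(Y_{kij})$ be a tensor with each $Y_k\in\mathbb M$, such as the Euclidean gradient $Y_{kij}=r\partial_kE_{ij}$. Write $Y_\tau=(Y_1,Y_2)$ and define

$$A_\alpha=Y_{\alpha33},\qquad K_\alpha=Y_{\beta\alpha\beta},\qquad P=Y_{\alpha\alpha3},\qquad R=Y_{123}-Y_{213}.$$

Primes denote the same quantities for a second tensor $Y'$. For $M',M\in\mathbb M$ put $U_\alpha(M',M)=M'_{\beta3}(M_{\alpha\beta}+M_{33}\delta_{\alpha\beta})$. We need two bilinear forms:

$$
\begin{aligned}
\mathcal Q(Y',Y)&=Y_3':Y_3+A'\cdot A+K'\cdot K+2P'P+R'R,\\
\mathcal J(Y',Y)&=U_\alpha(Y'_\alpha,Y_3)-U_\alpha(Y'_3,Y_\alpha).
\end{aligned}
$$

Neither depends on the choice of tangential frame. For a matrix field $M$, put $\varrho[M]=r\,n\cdot\operatorname{div}M$.

The first lemma uses no constitutive relation.

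**Lemma 4.** *Let $u,\pi$ and an $\mathbb M$-valued field $\Sigma$ be smooth in a ball centred at $0$, with $\operatorname{div}u=0$ and $\operatorname{div}\Sigma=\nabla\pi$. Put $E=Du$, $Y=r\nabla E$, $Y'=r\nabla\Sigma$, and*

$$\mathcal E=\frac1{|\mathbb S^2|\,r}\int_{B_r}\nabla\Sigma:\nabla E,\qquad I=\langle\pi\varrho[E]\rangle .$$

*Then $|\mathcal E|+|I|\le C\langle|Y'||Y|\rangle$, and*

$$
\langle(\mathcal Q+\mathcal J)(Y',Y)\rangle=\partial_s\mathcal E+I,\qquad
\langle r\nabla\pi\cdot r\operatorname{div}E\rangle=\partial_sI+I. \tag{6}
$$

*Proof.* Since $\operatorname{div}\operatorname{div}E=0$, we have $\int_{B_r}\nabla\pi\cdot\operatorname{div}E=|\mathbb S^2|\,rI$. Differentiating in $r$ gives the second identity.

For the remaining claims, scale to $r=1$. Let $\partial_j^\tau$ denote the Cartesian components of the tangential gradient. For scalar functions $\phi,\psi$,

$$
\langle\phi\,(n_j\partial_k-n_k\partial_j)\psi\rangle=\langle\partial_j^\tau\phi\,\partial_k^\tau\psi-\partial_k^\tau\phi\,\partial_j^\tau\psi\rangle . \tag{7}
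$$

To see this, extend both functions from $\mathbb S^2$ homogeneously of degree $0$ and apply the divergence theorem in $B_1$. The Jacobian on the right is homogeneous of degree $-2$, so its integrals over $B_1$ and $\mathbb S^2$ agree.

Let $T=\Sigma-\pi\,\mathrm{Id}$. Then $\operatorname{div}T=0$, and

$$
\nabla\Sigma:\nabla E=\partial_j(u_{i,k}\,\partial_kT_{ij}). \tag{8}
$$

Integrate (8) over $B_1$ and apply (7) with $\phi=u_{i,k}$ and $\psi=T_{ij}$. This gives

$$\mathcal E=\langle\mathcal N\rangle,\qquad \mathcal N=u_{i,\alpha\beta}\,\partial_\alpha T_{i\beta}-u_{i,\alpha\alpha}\,\partial_\beta T_{i\beta}.$$

We have $u_{i,jk}=Y_{jik}+Y_{kij}-Y_{ijk}$. In particular, $u_{\alpha,\beta\beta}=2K_\alpha+A_\alpha$ and $u_{\beta,\alpha\beta}=-A_\alpha$. Since $2\varrho[E]=(n_j\partial_k-n_k\partial_j)u_{j,k}$, formula (7) also gives

$$
I=\langle\nabla_\tau\pi\cdot(K+A)\rangle . \tag{9}
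$$

These two representations prove the bound on $|\mathcal E|+|I|$.

The contributions to $\mathcal N$ are as follows:

- The pressure contributes $2\nabla_\tau\pi\cdot(K+A)$.
- The rows $i=1,2$ of $\Sigma$ contribute $Y'_{\alpha\beta\gamma}Y_{\alpha\beta\gamma}-K'\cdot(2K+A)$.
- The row $i=3$ contributes $2Y'_{\alpha\beta3}Y_{\alpha\beta3}-R'R-2P'P-U_\alpha(Y'_\alpha,Y_3)$.

Moreover $\partial_\alpha\pi=K'_\alpha+Y'_{3\alpha3}$, so $\nabla_\tau\pi\cdot(K+A)=K'\cdot(K+A)+U_\alpha(Y_3',Y_\alpha)$. Therefore

$$Y':Y-\mathcal N=(\mathcal Q+\mathcal J)(Y',Y)-\nabla_\tau\pi\cdot(K+A).$$

Take averages, and use (9) and $\partial_s\mathcal E=\langle Y':Y\rangle-\mathcal E$. ∎

**Lemma 5.** *Let $V$ be any smooth $\mathbb M$-valued field. Put $Z=r\nabla V$ and $\Theta=\sqrt3\,|\langle Vn\rangle|$. Then*

$$
\langle\mathcal Q(Z,Z)\rangle\ge\|Z_3\|^2+\tfrac29\|Z_\tau\|^2+\Theta^2 . \tag{10}
$$

*Moreover $\langle\mathcal J(Z,Z)\rangle=\partial_sJ$ for a function $J(s)$ with $|J|\le C\|Z_\tau\|^2$.*

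*Proof.* Split $V$ into a scalar, a tangent vector field and a trace-free tangent tensor field:

$$e=V_{33},\qquad b_\alpha=V_{\alpha3},\qquad c_{\alpha\beta}=V_{\alpha\beta}+\tfrac12e\,\delta_{\alpha\beta}.$$

Let $A,K,P,R$ refer to $Z$. The Gauss–Weingarten formulas give

$$
\begin{aligned}
&A=\nabla_\tau e-2b,\qquad Z_{\alpha\beta3}=\nabla_\alpha b_\beta+\tfrac32e\,\delta_{\alpha\beta}-c_{\alpha\beta},\\
&Z_{\alpha\beta\gamma}=\nabla_\alpha c_{\beta\gamma}+\delta_{\alpha\beta}b_\gamma+\delta_{\alpha\gamma}b_\beta-\delta_{\beta\gamma}(b_\alpha+\tfrac12A_\alpha),
\end{aligned}
$$

where $\nabla_\alpha$ is the covariant derivative on $\mathbb S^2$. Thus

$$
P=\operatorname{div}_\tau b+3e,\qquad R=\operatorname{curl}_\tau b,\qquad K=\operatorname{div}_\tau c+2b-\tfrac12A. \tag{11}
$$

*The form $\mathcal J$.* For a second field $\tilde V$, set $j(V,\tilde V)=\langle U_\alpha(Z_\alpha,\tilde V)-U_\alpha(\tilde V,Z_\alpha)\rangle$. Integration by parts gives

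$$j=\big\langle\nabla_\tau b:\tilde c+\nabla_\tau\tilde b:c+\tfrac12(\tilde e\operatorname{div}_\tau b+e\operatorname{div}_\tau\tilde b)+\tfrac32e\tilde e-b\cdot\tilde b-c:\tilde c\big\rangle ,$$

which is symmetric. Hence $\langle\mathcal J(Z,Z)\rangle=j(V,\partial_sV)=\partial_sJ$ with $J=\frac12j(V,V)$. By definition $j$ vanishes when its first argument is a constant matrix. By symmetry, $2J=j(V,V-\langle V\rangle)$. Poincaré's inequality now bounds $J$.

*The form $\mathcal Q$.* Pointwise,

$$|Z_\tau|^2=\tfrac32|A|^2+|\nabla_\tau c|^2+4b\cdot\operatorname{div}_\tau c+4|b|^2+2\big|\nabla_\tau b+\tfrac32e\,\delta-c\big|^2 .$$

The Bochner identities on the unit sphere are

$$\|\nabla_\tau b\|^2=\|\operatorname{div}_\tau b\|^2+\|\operatorname{curl}_\tau b\|^2-\|b\|^2,\qquad \|\nabla_\tau c\|^2=2\|\operatorname{div}_\tau c\|^2-2\|c\|^2 .$$

Together with (11), they yield

$$\|Z_\tau\|^2=\big\langle\tfrac32|A|^2+2|K+\tfrac12A|^2+P^2+2R^2+(\operatorname{div}_\tau b)^2-6|b|^2\big\rangle .$$

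So (10) is equivalent to

$$
\big\langle5|A|^2+5|K|^2-4A\cdot K+16P^2+5R^2+12|b|^2-2(\operatorname{div}_\tau b)^2\big\rangle\ge9\Theta^2 . \tag{12}
$$

Expand in spherical harmonics. The term $5R^2$, the mean of $P$, and the divergence-free parts of $A,K,b$ contribute nonnegatively.

Let $\phi$ be a normalized harmonic with eigenvalue $\lambda>0$. We use the same letters for the coefficients of $e,P$ along $\phi$, and of $b,A,K$ along $\nabla_\tau\phi/\sqrt\lambda$. Then $A=\sqrt\lambda\,e-2b$ and $P=3e-\sqrt\lambda\,b$. This mode contributes

$$5A^2+5K^2-4AK+16P^2-2(\lambda-6)b^2\ \ge\ \tfrac{21}5A^2+16P^2-2(\lambda-6)b^2 .$$

For $\lambda=6$ this is nonnegative. For $\lambda\ge12$ it is nonnegative because

$$(\lambda-6)^2b^2=(3A-\sqrt\lambda P)^2\le\Big(\frac{15}7+\frac\lambda{16}\Big)\Big(\frac{21}5A^2+16P^2\Big),\qquad \frac{15}7+\frac\lambda{16}\le\frac{\lambda-6}2 .$$

For $\lambda=2$ the Hessian of $\phi$ is a multiple of the metric, so $\operatorname{div}_\tau c$ has no component along $\nabla_\tau\phi$. With $y=\sqrt2\,b$ we get $K=(3y-e)/\sqrt2$. The contribution is then

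$$\tfrac{321}2e^2-147ey+\tfrac{129}2y^2\ \ge\ 9(e+y)^2,$$

since $165^2<303\cdot111$. For $\phi=\sqrt3\,n_i$ we have $e+y=\sqrt3\,\langle Vn\rangle_i$. Summing over $i$ proves (12). ∎

The next lemma removes the viscosity at a pointwise cost.

**Lemma 6.** *Assume (H1). Let $S=S(E)$, $V=V(E)$ and $Z=r\nabla V$. Then*

$$(\mathcal Q+\mathcal J)(r\nabla S,r\nabla E)\ge(\mathcal Q+\mathcal J)(Z,Z)-\tfrac1{25}|Z|^2-\tfrac16|Z_\tau||Z_3| .$$

*Proof.* By (4), the left side equals $(\mathcal Q+\mathcal J)(Z+\eta,Z-\eta)$, where $\eta_k=\xi_kN$ and $\xi_k=\iota N:Z_k$.

The form $\mathcal Q$ is symmetric, so its error is $-\mathcal Q(\eta,\eta)$. Rotate the frame so that $\xi_2=0$. Then

$$\mathcal Q(\eta,\eta)=\xi_3^2+\xi_1^2\big(N_{33}^2+N_{11}^2+N_{12}^2+2N_{13}^2+N_{23}^2\big)\le|\xi|^2\le\tfrac1{25}|Z|^2 .$$

Since $\mathcal J(\eta,\eta)=0$, the error in $\mathcal J$ is

$$\mathcal J(\eta,Z)-\mathcal J(Z,\eta)=\iota\big[(N:Z_\alpha)(M_\alpha:Z_3)-(N:Z_3)(M_\alpha:Z_\alpha)\big].$$

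Here $M_\alpha\in\mathbb M$ represents the functional $U_\alpha(N,\cdot)+U_\alpha(\cdot,N)$.

For $M\in\mathbb M$ we have $U_1(M,M)=M_{12}M_{23}-M_{13}M_{22}$ and $\sum_iM_{ii}^2\ge\frac32M_{22}^2$. Hence $|2U_1(M,M)|\le|M|^2/\sqrt3$, and likewise for $U_2$. It follows that $|M_\alpha|\le1/\sqrt3$. The Cauchy–Schwarz inequality for bivectors bounds the error by

$$\tfrac1{5\sqrt3}(|Z_1|+|Z_2|)|Z_3|\le\tfrac16|Z_\tau||Z_3| .\qquad∎$$

Finally we recall Beckner's sharp Sobolev inequality [2, Theorem 6], on $\mathbb S^2$ with exponent $5/2$. If $\Pi_j$ is the projection onto harmonics of degree $j$, then

$$
\|\phi\|_{5/2}^2\le\sum_{j\ge0}\Lambda_j\|\Pi_j\phi\|^2,\qquad \Lambda_j=\prod_{i=0}^{j-1}\frac{5i+6}{5i+4}. \tag{13}
$$

Here $\Lambda_0=1$, $\Lambda_1=\frac32$, $\Lambda_2=\frac{11}6$, and the increments $\Lambda_{j+1}-\Lambda_j$ decrease. Hence $\Lambda_j\le\frac43+\frac1{12}\lambda_j$, where $\lambda_j=j(j+1)$. Apply this bound to $\phi=|\nabla_\tau\psi|$, and use $|\nabla_\tau\phi|\le|\nabla_\tau^2\psi|$ and Bochner's identity. We obtain

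$$
\|\nabla_\tau\psi\|_{5/2}^2\le\sum_{j\ge1}\lambda_j\Big(\frac54+\frac{\lambda_j}{12}\Big)\|\Pi_j\psi\|^2 . \tag{14}
$$

## 4. The weighted second-derivative estimate

**Proposition 7.** *There are absolute constants $\theta_0\in(0,\frac12)$ and $C$ with the following property. Assume (H1). Let $u,\pi$ and an $\mathbb M$-valued field $G$ be smooth on $\overline{B_1}$, with*

$$\operatorname{div}u=0,\qquad\operatorname{div}(S(Du)+G)=\nabla\pi .$$

*Then, for $0<\theta\le\theta_0$ and $V=V(Du)$,*

$$\int_{B_{1/2}}\frac{|\nabla V|^2}{|x|^{1+2\theta}}\le C\int_{B_1}|\nabla V|^2+\frac C{\nu(0)}\int_{B_1}\frac{|\nabla G|^2}{|x|^{1+2\theta}} .$$

*Proof.* We use Lemma 4 with $\Sigma=S+G$. Put $Z=r\nabla V$ and

$$X_1=\|Z_\tau\|,\qquad X_2=\|Z_3\|,\qquad X=\|Z\|,\qquad \Gamma=\nu(0)^{-1/2}\|r\nabla G\| .$$

Define also

$$d=r\operatorname{div}V,\qquad z=V\,r\nabla\log a,\qquad \sigma=a^{-1}r\nabla\pi,\qquad \ell=\|d\|+\|z\| .$$

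Then $r\operatorname{div}E=(d-z)/a$ and $\|\sigma-d-z\|\le C\Gamma$. By (2) and (3), $|z|\le\frac16|Z|$. In particular $\ell\le CX$, and

$$\|d\|^2-\|z\|^2=\ell^2-2\ell\|z\|\ge\ell^2-\tfrac13\ell X .$$

Add the two identities (6) and apply Lemmas 5 and 6. This gives

$$
\tfrac29X_1^2+X_2^2+\Theta^2-\tfrac1{25}X^2-\tfrac16X_1X_2+\ell^2-\tfrac13\ell X\le\partial_s(\mathcal E+I-J)+2I+C\Gamma X. \tag{15}
$$

It remains to estimate the pressure term $I$. Set

$$m=\|v\|,\qquad \bar v=\langle v\rangle,\qquad \tilde\pi=\pi-\Pi_0\pi-\tfrac38\Pi_1\pi .$$

Poincaré's inequality gives

$$
m^2-\bar v^2\le\tfrac12X_1^2 . \tag{16}
$$

Below, the estimates that involve division by $m$ are trivial on spheres where $m=0$.

**Step 1: the first harmonic of the pressure.** From $\operatorname{div}\Sigma=\nabla\pi$, $\operatorname{div}\operatorname{div}E=0$ and the divergence theorem,

$$\langle\pi n\rangle=\langle\Sigma n\rangle,\qquad\langle\varrho[E]\rangle=0,\qquad\langle\varrho[E]\,n\rangle=\langle En\rangle .$$

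Hence

$$I=\langle\tilde\pi\varrho[E]\rangle+\tfrac38I_1,\qquad I_1=3\langle\Sigma n\rangle\cdot\langle En\rangle .$$

Constant matrices do not contribute to these moments. By Poincaré's inequality, the contribution of $G$ to $I_1$ is therefore at most $C\Gamma X$.

For the contribution of $S$, put $L=\log(a(v)/a(m))$. Then

$$\langle Sn\rangle\cdot\langle En\rangle=\langle e^LVn\rangle\cdot\langle e^{-L}Vn\rangle\le|\langle(\cosh L)\,Vn\rangle|^2 .$$

By (3) and the inequality $\cosh(t/5)-1\le(\cosh t-1)/25$,

$$\langle v(\cosh L-1)\rangle\le\frac{\langle(v-m)^2\rangle}{50m}=\frac{m-\bar v}{25}\le\frac{X_1}{25\sqrt2}.$$

With (2), this gives $I_1\le(\Theta+X_1/25)^2+C\Gamma X$. Therefore

$$
\tfrac34I_1\le\Theta^2+\tfrac1{200}X_1^2+C\Gamma X. \tag{17}
$$

**Step 2: the size of $\tilde\pi$.** Put $a_0=a(m/3)$ and $\kappa=10^{1/10}$. By (3), $(a/a_0)^{10}\le1+9v^2/m^2$. Hence $\|a\|_{10}\le\kappa a_0$.

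Solve $-\Delta_\tau\psi=\tilde\pi-\frac38\Pi_1\tilde\pi$. Then $\|\tilde\pi\|^2=\langle a\sigma_\tau\cdot\nabla_\tau\psi\rangle$. By (14),

$$\|\nabla_\tau\psi\|_{5/2}^2\le\tfrac{17}{24}\cdot\tfrac{25}{64}\|\Pi_1\tilde\pi\|^2+\tfrac7{24}\sum_{j\ge2}\|\Pi_j\tilde\pi\|^2\le\tfrac7{24}\|\tilde\pi\|^2 .$$

Hölder's inequality with exponents $10,2,5/2$ gives

$$
\|\tilde\pi\|\le\sqrt{7/24}\;\kappa\,a_0\|\sigma_\tau\|\le0.68\,a_0\|\sigma_\tau\| , \tag{18}
$$

where we used $\kappa^2<1.585$.

**Step 3: truncating the viscosity from below.** Write $E=E^{(1)}+E^{(2)}$ with $E^{(1)}=V/\max(a,a_0)$. Both parts are locally Lipschitz for $r>0$.

Almost everywhere on $\{a\ge a_0\}$ we have $\varrho[E^{(1)}]=(d_3-z_3)/a$. On $\{a<a_0\}$ we have $v<m/3$ and

$$a_0\varrho[E^{(1)}]=d_3-V_{33}\,\partial_s\log a_0,\qquad |\partial_s\log a_0|\le\frac{X_2}{5m}.$$

Thus $a_0\|\varrho[E^{(1)}]\|\le\|d_3\|+\|z_3\|+\frac1{15}\sqrt{2/3}\,X_2$. Also

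$$(\|d_\tau\|+\|z_\tau\|)(\|d_3\|+\|z_3\|)\le\tfrac12\ell^2 .$$

Combining these with (18),

$$
\langle\tilde\pi\varrho[E^{(1)}]\rangle\le0.34\,\ell^2+\tfrac1{25}\ell X_2+C\Gamma X . \tag{19}
$$

**Step 4: the region of small viscosity.** The field $E^{(2)}$ vanishes where $a\ge a_0$. By (3),

$$a_0|E^{(2)}|\le\big(v^{4/5}(m/3)^{1/5}-v\big)_+\le\tfrac1{32}(m-v)_+ .$$

The last step is the weighted AM–GM inequality, since $(155/128)^4\cdot\frac5{32}>\frac13$. Next, $(m-v)_+\le|m-\bar vv/m|$, and the right side has squared norm $m^2-\bar v^2$. By (16),

$$
a_0\|E^{(2)}\|\le\frac{X_1}{32\sqrt2}. \tag{20}
$$

Put $\zeta=E^{(2)}n$. As in (11), $\varrho[E^{(2)}]=\partial_s\zeta_3+\operatorname{div}_\tau\zeta_\tau+3\zeta_3$. Integrating by parts,

$$
\langle\tilde\pi\varrho[E^{(2)}]\rangle=\partial_s\langle\tilde\pi\zeta_3\rangle-\langle a\sigma\cdot(\zeta-\zeta^\flat)\rangle+3\langle\tilde\pi\zeta_3\rangle . \tag{21}
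$$

Here $\zeta_3^\flat=(\Pi_0+\frac38\Pi_1)\zeta_3$, and $\zeta^\flat_\tau$ is $\frac38$ times the orthogonal projection of $\zeta_\tau$ onto gradients of first harmonics.

Let $*$ stand for either $3$ or $\tau$. Since $(\frac58)^2+\frac32(\frac38)^2<1$, inequalities (13) and (14) give

$$\|\zeta_*-\zeta_*^\flat\|^2+\|\zeta_*^\flat\|_{5/2}^2\le\|\zeta_*\|^2 .$$

Split the sphere into $\{a<a_0\}$ and its complement, where $\zeta=0$. Then

$$\|a(\zeta_*-\zeta^\flat_*)\|^2\le a_0^2\|\zeta_*-\zeta_*^\flat\|^2+\|a\|_{10}^2\|\zeta^\flat_*\|_{5/2}^2\le\kappa^2a_0^2\|\zeta_*\|^2 .$$

By this, (18) and (2), the last two terms of (21) sum to at most

$$\kappa a_0\Big(\|\sigma_3\|\|\zeta_3\|+\|\sigma_\tau\|\|\zeta_\tau\|+\sqrt{\tfrac{21}8}\,\|\sigma_\tau\|\|\zeta_3\|\Big)\le\kappa a_0\|\sigma\|\Big(\sqrt{\tfrac{29}8}\,\|\zeta_3\|+\|\zeta_\tau\|\Big)\le\kappa\sqrt{\tfrac{35}{12}}\;a_0\|\sigma\|\|E^{(2)}\| .$$

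Inserting (20),

$$
\langle\tilde\pi\varrho[E^{(2)}]\rangle\le\partial_s\langle\tilde\pi\zeta_3\rangle+\tfrac1{20}\ell X_1+C\Gamma X . \tag{22}
$$

**Step 5: absorption.** Put $\mathcal H=\mathcal E+I-J+2\langle\tilde\pi\zeta_3\rangle$. This is a locally Lipschitz function of $s$. By Lemmas 4 and 5 and by (4), (18) and (20),

$$|\mathcal H|\le CX(X+\Gamma).$$

Insert (17), (19) and (22) into (15). With $W=\frac13X+\frac1{10}(X_1+\frac45X_2)$, we obtain, for almost every $s$,

$$\partial_s\mathcal H+C\Gamma X\ge\big(\tfrac29-\tfrac1{25}-\tfrac1{200}\big)X_1^2-\tfrac16X_1X_2+\tfrac{24}{25}X_2^2+0.32\,\ell^2-\ell W .$$

We have $0.32\,\ell^2-\ell W\ge-W^2/1.28$. By Cauchy–Schwarz,

$$\frac{W^2}{1.28}\le\frac{13/30}{1.28}\Big(\tfrac13X^2+\tfrac1{10}\big(X_1+\tfrac45X_2\big)^2\Big)\le0.147X_1^2+0.055X_1X_2+0.135X_2^2 .$$

Therefore

$$\partial_s\mathcal H+C\Gamma X\ge0.03X_1^2-0.222X_1X_2+0.825X_2^2\ge\tfrac1{100}X^2 .$$

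Let $\chi(r)$ be a cutoff with values in $[0,1]$, equal to $1$ for $r\le\frac12$ and to $0$ near $r=1$. Multiply by $r^{-2\theta}\chi$ and integrate in $s$. There is no boundary term at $r=0$, because $X,\Gamma=O(r)$. We get

$$\int r^{-2\theta}\chi X^2\,ds\le C\theta\int r^{-2\theta}\chi X^2\,ds+C\int_{1/2<r<1}X^2\,ds+C\int_{r<1}r^{-2\theta}\Gamma^2\,ds .$$

Choose $\theta_0$ so that $C\theta_0\le\frac12$, and absorb the first term. ∎

Let $\mathbb P$ denote the Leray projection on $\Omega$.

**Corollary 8.** *Assume (H1), let $q>3$, and put $\theta=\min\{\theta_0,\frac12(1-3/q)\}$. Every divergence-free $u\in H^\infty$ satisfies*

$$\|\nabla u\|_{C^\theta}\le C\big(\|\nabla u\|_{L^2}+\|\nabla V(Du)\|_{L^2}+\|\mathbb P\operatorname{div}S(Du)\|_{L^q}\big).$$

*The constant depends only on $q$, $\Omega$ and a lower bound for $\nu(0)$.*

*Proof.* Put $G=-2D\Delta^{-1}\mathbb P\operatorname{div}S$. This field is smooth and $\mathbb M$-valued, and $\operatorname{div}(S+G)$ is a gradient. By the Calderón–Zygmund inequality, $\|\nabla G\|_{L^q}\le C\|\mathbb P\operatorname{div}S\|_{L^q}$.

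Apply Proposition 7 around an arbitrary point $x_0$. Since $\theta<1-3/q$, Hölder's inequality bounds the weighted integral of $|\nabla G|^2$. By (5), $|\nabla^2u|\le3|\nabla E|\le C|\nabla V|$. Hence, for $\rho\le\frac12$,

$$\int_{B_\rho(x_0)}|\nabla^2u|^2\le C\rho^{1+2\theta}\big(\|\nabla V\|_{L^2}^2+\|\nabla G\|_{L^q}^2\big).$$

Morrey's lemma completes the proof. ∎

## 5. Proof of Theorem 1

From now on, norms and inner products are taken over $\Omega$.

### 5.1. Local existence and continuation

**Lemma 9.** *Assume (H1). Let $k\ge2$ and $\theta\in(0,1)$, and let $u\in H^\infty$ be divergence-free with $\|u\|_2+\|\nabla u\|_{C^\theta}\le M$. Then $E=Du$ satisfies*

$$\int\nabla^kS(E):\nabla^kE\ge\tfrac12\nu(0)\|\nabla^kE\|_2^2-C(k,\theta,M,\nu).$$

*Proof.* The difference $\nabla^kS(E)-S'(E)\nabla^kE$ is a sum of bounded coefficients times products $\prod_i\nabla^{j_i}E$, where $1\le j_i<k$ and $\sum j_i=k$.

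Let $E_\delta$ be a mollification of $E$ at scale $\delta$. The Gagliardo–Nirenberg inequality, applied to $E-E_\delta$, gives

$$\|\nabla^jE\|_{2k/j}\le C(M\delta^\theta)^{1-j/k}\|\nabla^kE\|_2^{j/k}+C(\delta,M).$$

For any $\varepsilon>0$ and small enough $\delta$, each product therefore has $L^2$ norm at most $\varepsilon\|\nabla^kE\|_2+C_\varepsilon$. Since $S'(E)\ge\nu(0)$, the claim follows. ∎

Combine Lemma 9 with the standard bound $|(\nabla^k(u\cdot\nabla u),\nabla^ku)|\le C\|\nabla u\|_\infty\|\nabla^ku\|_2^2$. On bounded time intervals, smooth solutions of (1) then satisfy

$$
\frac d{dt}\big(\|u\|_2^2+\|\nabla^ku\|_2^2\big)\le C(k,\theta,M,\nu,f)\big(1+\|u\|_{H^k}^2\big). \tag{23}
$$

The same inequality holds for the Fourier-truncated equations. For $\theta=\frac12$ we may take $M=C\|u\|_{H^3}$. The usual compactness argument thus gives a local $H^\infty$ solution, with a lifespan controlled by $\|u_0\|_{H^3}$ and $f$. Smoothness in time follows from the equation. Uniqueness follows from the monotonicity of $S$ and Gronwall's inequality.

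Suppose that the maximal existence time $T_*$ is finite, and fix $t_1\in(0,T_*)$. By (23), we reach a contradiction once we bound $\|u\|_2+\|\nabla u\|_{C^\theta}$ on $[t_1,T_*)$ for some $\theta>0$. Constants below may depend on the data, $t_1$ and $T_*$.

### 5.2. The classical energy estimates

We recall these estimates (see [13]) for completeness. Put $p_0=11/5$. The energy identity, (H2) and Korn's inequality bound $\sup_t\|u\|_2$ and $\int_0^{T_*}\|\nabla u\|_{p_0}^{p_0}\,dt$.

Let $\mathcal I=\int\nabla S:\nabla E$. Testing (1) with $-\Delta u$ gives

$$
\mathcal I\le(\partial_tu-f,\Delta u)+\|\nabla u\|_3^3 . \tag{24}
$$

By (5), (H2), Sobolev's inequality for $|E|^{p_0/2}$, and Korn's inequality,

$$\|\nabla^2u\|_2^2\le C\mathcal I,\qquad \|\nabla u\|_{3p_0}^{p_0}\le C\big(\mathcal I+\|\nabla u\|_{p_0}^{p_0}\big).$$

Hölder's inequality gives

$$\|\nabla u\|_3^3\le\big(\|\nabla u\|_2^2\,\|\nabla u\|_{p_0}^{p_0}\big)^{2/5}\big(\|\nabla u\|_{3p_0}^{p_0}\big)^{3/5}.$$

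Young's and Gronwall's inequalities in (24) now bound $\sup_t\|\nabla u\|_2$.

Put $w=\partial_tu$ and $\mathcal D=\int\partial_tS:\partial_tE\ge\frac12\nu(0)\|\nabla w\|_2^2$. Differentiate (1) in time and test with $w$:

$$\tfrac12\tfrac d{dt}\|w\|_2^2+\mathcal D\le C\|\nabla u\|_2\|w\|_2^{1/2}\|w\|_{H^1}^{3/2}+\|\partial_tf\|_2\|w\|_2 .$$

This bounds $\sup_t\|w\|_2$ and $\int_0^{T_*}\mathcal D\,dt$. Return to (24) and use $\|\nabla u\|_3^3\le C\|\nabla u\|_2^{3/2}\|\nabla^2u\|_2^{3/2}$. This bounds $\sup_t\mathcal I$. Altogether,

$$
\sup_{t<T_*}\big(\|u\|_{H^2}+\|\nabla V\|_2+\|w\|_2\big)+\int_0^{T_*}\mathcal D\,dt\le C. \tag{25}
$$

Consequently $g=f-u\cdot\nabla u$ satisfies

$$
\|g\|_2+\|g\|_6\le C,\qquad \|\partial_tg\|_2\le C(1+\mathcal D^{1/2}). \tag{26}
$$

### 5.3. The time derivative

**Proposition 10.** *There is $q\in(3,6)$ such that $\sup_{t_1\le t<T_*}\|\partial_tu(t)\|_q<\infty$.*

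*Proof.* Fix $t_0\in[t_1,T_*)$. No constant below depends on $t_0$. For $0<h\le t_1$, put $t=t_0-h$ and

$$\mathcal B(h)=\int B\big(E(t),E(t_0)\big)\,dx,\qquad\Phi(h)=\int_t^{t_0}\mathcal D,\qquad\Psi(h)=\int_0^h\Phi .$$

By Lemma 3, Cauchy–Schwarz and (5),

$$
\mathcal B(h)\le\tfrac7{11}\,h\int_t^{t_0}\|\partial_tV\|_2^2\le\tfrac{175}{264}\,h\,\Phi(h). \tag{27}
$$

Test the equation at the two times $t$ and $t_0$ with $w(t)$. This gives

$$\mathcal B'(h)=-\big(S(t)-S(t_0),Dw(t)\big)=\big(w(t)-w(t_0),w(t)\big)-\big(g(t)-g(t_0),w(t)\big).$$

The energy identity for $w$ reads

$$\tfrac12\|w(t)\|_2^2-\tfrac12\|w(t_0)\|_2^2=\Phi(h)-\int_t^{t_0}(\partial_tg,w).$$

By (25) and (26), the terms containing $g$ in these two identities are at most $Ch+C(h\Phi)^{1/2}$ in absolute value. Thus, for any $\delta>0$,

$$\mathcal B'(h)\ge(1-\delta)\Phi(h)+\tfrac12\|w(t)-w(t_0)\|_2^2-C_\delta h .$$

Integrate in $h$ and use (27):

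$$
(1-\delta)\Psi(h)+\tfrac12\int_{t_0-h}^{t_0}\|w-w(t_0)\|_2^2\le\tfrac{175}{264}\,h\,\Psi'(h)+C_\delta h^2 . \tag{28}
$$

Since $264/175>3/2$, we can fix $\delta$ so that $\omega=\frac{264}{175}(1-\delta)$ lies in $(\frac32,2)$. Then (28) gives the monotonicity formula

$$(h^{-\omega}\Psi)'\ge-Ch^{1-\omega}.$$

The right side is integrable at $0$, and $\Psi(t_1)\le C$. Hence $\Psi(h)\le Ch^\omega$. For $h\le t_1/2$ it follows that $\Phi(h)\le\Psi(2h)/h\le Ch^{\omega-1}$.

Let $w_h$ be the time average of $w$ over $[t_0-h,t_0]$. By (28) and the bound on $\Phi$,

$$\|w(t_0)-w_h\|_2^2\le Ch^{\omega-1},\qquad\|\nabla w_h\|_2^2\le C\,\Phi(h)/h\le Ch^{\omega-2}.$$

Take $h=4^{-j}$ with $j$ large. The part of $w(t_0)$ with frequencies in $[2^j,2^{j+1})$ then has $L^2$ norm at most $C2^{-j(\omega-1)}$. So $w(t_0)$ is bounded in $H^{\omega'}$ for every $\omega'<\omega-1$. Since $\omega-1>\frac12$, Sobolev's embedding proves the claim. ∎

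### 5.4. Conclusion

At each time, $\mathbb P\operatorname{div}S=w-\mathbb Pg$. By Proposition 10 and (26), this is bounded in $L^q$ on $[t_1,T_*)$ for some $q>3$. Corollary 8 and (25) then bound $\|\nabla u\|_{C^\theta}$ on $[t_1,T_*)$. By §5.1, this contradicts $T_*<\infty$. Theorem 1 is proved. ∎

**Remark.** The Hölder bound depends on $\nu$ only through $c_0$ and $\|\partial_tu(0)\|_2$. It is therefore uniform as $\mu\downarrow0$ for $\nu=\nu_0+\nu_1(\mu+y^2)^{(p-2)/2}$ with $\nu_0,\nu_1>0$. The compactness provided by (25) then gives a global solution for Ladyzhenskaya's non-smooth law $\nu_0+\nu_1y^{p-2}$, $11/5\le p\le5/2$, with $\nabla u\in L^\infty_{\rm loc}((0,\infty);C^\theta)$.

## 6. Proof of Theorem 2

**Smooth periodic solutions.** Assume (H1), and let $g$ be a smooth mean-zero vector field on a torus. We claim that $-\mathbb P\operatorname{div}S(Du)=\lambda\,\mathbb Pg$ has a smooth, divergence-free, mean-zero solution for every $\lambda\in[0,1]$.

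The set of such $\lambda$ contains $0$. It is open by the implicit function theorem, applied from $H^5$ to $H^3$ on divergence-free mean-zero fields. Indeed, the linearization at a smooth solution is a coercive Stokes operator with smooth coefficients, and $H^5$ solutions are smooth by difference quotients.

The set is also closed. Testing with $u$ and $-\Delta u$ bounds $\|\nabla u\|_2$ and $\|\nabla V\|_2$. Corollary 8 bounds $\nabla u$ in $C^\theta$, and Lemma 9 then bounds every Sobolev norm. This proves the claim.

**Approximation.** Let $u$ be as in Theorem 2, and let $S$ and $V$ correspond to its power law. After translation and scaling, $u$ is a solution near $\overline{B_4}$. A cutoff and a Bogovskiĭ correction give a divergence-free $\tilde u\in W_0^{1,p}(B_4)$ equal to $u$ on $B_3$. Regard $\tilde u$ as a function on a large torus.

Let $\nu_k(y)=(\mu+\frac1k+y^2)^{(p-2)/2}$, which satisfies (H1), and let $S_k$ be the corresponding stress. Let $M_k$ be the mollification of $S(D\tilde u)$ at scale $1/k$. Let $u_k$ be the smooth periodic solution of

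$$\mathbb P\operatorname{div}\big(S_k(Du_k)-M_k\big)=0 .$$

Test with $u_k-\tilde u$ and use monotonicity:

$$\|Du_k-D\tilde u\|_p^{p-1}\le C\|M_k-S_k(D\tilde u)\|_{p'}\to0 .$$

By Korn's inequality, $\nabla u_k\to\nabla\tilde u$ in $L^p$.

**Uniform estimate.** For large $k$, the field $\operatorname{div}M_k$ is a gradient in $B_2$. Hence $\operatorname{div}S_k(Du_k)=\nabla\pi_k$ there.

Put $V_k=\nu_k^{1/2}Du_k$ and $T_k=S_k-\pi_k\mathrm{Id}$. By (4), $|\nabla T_k|\le C\nu_k^{1/2}|\nabla V_k|$ in $B_2$. Multiply (8) by the square of a cutoff, integrate, and use (5):

$$\int_{B_1}|\nabla V_k|^2\le C\int_{B_2}\nu_k(|Du_k|)\,|\nabla u_k|^2\le C .$$

Apply Proposition 7 with $G=0$, rescaled to balls of radius $\frac12$ centred in $B_{1/2}$. Its constants do not depend on $k$. By Morrey's lemma, $V_k$ is bounded in $C^{\theta_0}(B_{1/4})$. Passing to the limit gives $V(Du)\in C^{\theta_0}(B_{1/4})$.

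For $p\ge2$ we have $|E-E'|^p\le C|V(E)-V(E')|^2$. Hence $Du\in C^{2\theta_0/p}_{\rm loc}$. Since $\Delta u=2\operatorname{div}Du$, interior Schauder estimates give $\nabla u\in C_{\rm loc}^{2\theta_0/p}$. ∎

## References

1. H. Amann, Stability of the rest state of a viscous incompressible fluid, *Arch. Rational Mech. Anal.* 126 (1994).
2. W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality, *Ann. of Math.* 138 (1993).
3. D. Bothe, J. Prüss, $L_p$-theory for a class of non-Newtonian fluids, *SIAM J. Math. Anal.* 39 (2007).
4. M. Bulíček, P. Kaplický, D. Pražák, Time regularity of flows of non-Newtonian fluids with critical power-law growth, arXiv:1802.10053.
5. H. O. Cordes, Über die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen, *Math. Ann.* 131 (1956).
6. F. Crispo, P. Maremonti, A high regularity result of solutions to modified $p$-Stokes equations, arXiv preprint (2013).
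7. L. Diening, P. Kaplický, S. Schwarzacher, Campanato estimates for the generalized Stokes system, arXiv:1211.3893.
8. J. Frehse, S. Schwarzacher, On regularity of the time derivative for degenerate parabolic systems, arXiv:1501.04876.
9. P. Kaplický, J. Málek, J. Stará, Global-in-time Hölder continuity of the velocity gradients for fluids with shear-dependent viscosities, *NoDEA* 9 (2002).
10. A. Koshelev, *Regularity Problem for Quasilinear Elliptic and Parabolic Systems*, Lecture Notes in Math. 1614, Springer, 1995.
11. O. A. Ladyzhenskaya, *The Mathematical Theory of Viscous Incompressible Flow*, 2nd ed., Gordon and Breach, 1969.
12. O. A. Ladyzhenskaya, G. A. Seregin, Smoothness of solutions of equations describing generalized Newtonian flows and estimates for the dimensions of their attractors, *Izv. Math.* 62 (1998).
13. J. Málek, J. Nečas, M. Rokyta, M. Růžička, *Weak and Measure-valued Solutions to Evolutionary PDEs*, Chapman & Hall, 1996.
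14. R. Mishra, Where Navier–Stokes singularities live, and a minimal relaxation-time correction that removes them, arXiv:2612.08050.
15. J. Nečas, V. Šverák, On regularity of solutions of nonlinear parabolic systems, *Ann. Scuola Norm. Sup. Pisa* 18 (1991).
16. M. Pokorný, Cauchy problem for the non-Newtonian viscous incompressible fluid, *Appl. Math.* 41 (1996).
17. G. A. Seregin, Interior regularity for solutions to the modified Navier–Stokes equations, *J. Math. Fluid Mech.* 1 (1999).
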